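\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\L}{\mathrm{L}}
\newcommand{\Hone}{\mathrm{H}^1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title{$\L^p$ estimates for an entangled quadrilinear form with a rough kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the entangled quadrilinear form of Kova\v{c} and Durcik when its symbol is bounded and its kernel satisfies only H\"ormander's integral condition, and when its kernel is homogeneous with angular part in the Hardy space $\Hone(\mathbb S^1)$. For both classes of kernels we determine the exact range of exponents.
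\end{abstract}
\maketitle

\section{Introduction}
Evaluating four Schwartz functions on $\R^2$ at the corners of a rectangle gives the correlation
\[
\Gamma(s,t):=\int_{\R^2}F_1(x,y)F_2(x+s,y)F_3(x+s,y+t)F_4(x,y+t)\,dxdy,
\]
which is again a Schwartz function. For a tempered distribution $K$ on $\R^2$ put
\[
\Lambda_K(F_1,F_2,F_3,F_4):=\langle K,\Gamma\rangle .
\]
This is the \emph{entangled} quadrilinear form with symbol $m=\widehat K$. We are interested in the estimate
\begin{equation}\label{main}
|\Lambda_K(F_1,F_2,F_3,F_4)|\le C\prod_{j=1}^4\|F_j\|_{\L^{p_j}(\R^2)},
\end{equation}
where, throughout the paper, $1\le p_j\le\infty$ and $\sum_j1/p_j=1$. Durcik proved \eqref{main} for $p_j=4$ in \cite{D1}, and for $2<p_j\le\infty$ in \cite{D2}, under the assumption\footnote{The notation $A\lesssim B$ means $A\le CB$ with a constant that may depend on the exponents, on fixed auxiliary functions and on parameters shown as subscripts. Estimates containing $\eps$ hold for all $0<\eps<1$, with a constant depending on $\eps$.} that $|\partial^\alpha m(\zeta)|\lesssim|\zeta|^{-|\alpha|}$ up to a large order.

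We replace this assumption by either of two classical hypotheses of the linear theory. The first is H\"ormander's condition: away from the origin $K$ is a locally integrable function, and
\[
[K]:=\sup_{w\ne0}\int_{|z|>2|w|}|K(z-w)-K(z)|\,dz<\infty .
\]
Call $p_i$ and $p_j$ \emph{adjacent} if $i-j$ is odd, that is, if $F_i$ and $F_j$ share a variable.

\begin{theorem}\label{thm:hor}
The estimate \eqref{main} holds with $C\lesssim\|\widehat K\|_\infty+[K]$, for every $K$ for which this quantity is finite, if and only if no two adjacent exponents are infinite.
\end{theorem}

The second hypothesis involves no modulus of continuity. An \emph{atom} on $\mathbb S^1$ is a function with integral zero which is supported in an arc $A$ and bounded by $1/|A|$. The space $\Hone(\mathbb S^1)$ consists of the sums $\Omega=\sum_ic_ia_i$ of multiples of atoms, normed by the infimum of $\sum_i|c_i|$. It contains all functions in $\L\log\L$ with integral zero.

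\begin{theorem}\label{thm:rough}
The estimate \eqref{main} holds with $C\lesssim\|\Omega\|_{\Hone}$ for all kernels
\[
K(z)=\mathrm{p.v.}\,\frac{\Omega(z/|z|)}{|z|^2},\qquad\Omega\in\Hone(\mathbb S^1),
\]
if and only if at most one exponent is infinite.
\end{theorem}

Both theorems cover all $1<p_j<\infty$, and to our knowledge both are new already for $p_j=4$. Theorem \ref{thm:hor} contains the main theorem of \cite{D2}. It also determines how many derivatives of the symbol are needed. Let $\Psi\in C_c^\infty(\R^2\setminus\{0\})$ equal one for $1\le|\zeta|\le2$.

\begin{corollary}\label{cor}
If $\sup_{r>0}\|m(r\,\cdot)\Psi\|_{W^{\gamma,2}}<\infty$ for some $\gamma>1$, then \eqref{main} holds in the range of Theorem \ref{thm:hor}. There is a symbol with $|m(\zeta)|+|\zeta||\nabla m(\zeta)|\lesssim1$ for which \eqref{main} fails for every choice of exponents.
\end{corollary}

The first assertion follows from the classical fact that such symbols are bounded and have $[K]<\infty$, which goes back to \cite{Hor}. The second is proved in Section \ref{sec:ex}.

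We recall the related work. Linear singular integrals with $\Omega\in\L\log\L$ were bounded by Calder\'on and Zygmund \cite{CZ}, and those with $\Omega\in\Hone$ by Connett \cite{Con} and by Ricci and Weiss \cite{RW}. For $F_4=1$ the form $\Lambda_K$ is dual to the twisted paraproduct of Demeter and Thiele \cite{DT}. Kova\v{c} \cite{Kov} bounded that operator, for smooth symbols, by way of a dyadic model of $\Lambda_K$. Durcik, Slav\'ikov\'a and Thiele \cite{DST} obtained sparse bounds for a class of cubical forms with smooth symbols, which for $\Lambda_K$ again give the range $p_j>2$. Entangled forms with shifted kernels appear in \cite{DKST}.

The results closest to Theorem \ref{thm:rough} concern the case $F_4=1$. Lin and Slav\'ikov\'a \cite{LS} bounded the twisted paraproduct with $\Omega\in\L^q$, $q>1$, into $\L^p$ for $1\le p<2$, and found the sharp condition on $q$ for $p<1$. Odd $\Omega\in\L^1$ are covered by the bounds for the triangular Hilbert transform due to OpenAI \cite{O1} and to Li, Liu, Wang and Wu \cite{LLWW}. Letting $F_4\to1$ in Theorem \ref{thm:rough} bounds this operator into $\L^p$ for all $1<p<\infty$ and all $\Omega\in\Hone$.

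Our proofs rest on two weighted versions of Kova\v{c}'s square function estimate, Propositions \ref{prop:coupling} and \ref{prop:rows}. The first allows an arbitrary bounded weight at each scale, and its bound involves only the marginals of the weights. This makes it insensitive to the shear produced by a narrow atom. Both are proved by telescoping a trace function of a Gram matrix, an idea used for the triangular Hilbert transform in \cite{O1}. A trace energy with logarithmic growth, a normalization by row and column densities, and the recovery of a term from resolvents at several parameters all appear in \cite{LLWW}, and Proposition \ref{prop:rows} uses versions of these three devices. Theorem \ref{thm:hor} is reduced to a single model form by rearranging the two coordinate axes. This is in the spirit of Figiel's treatment of shifts \cite{Fig} and of averaging over random grids, see \cite{Hyt}. For Theorem \ref{thm:rough} we combine uniform bounds with decay at one tuple of exponents, following the scheme of \cite{DR}.

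One part of the linear theory remains out of our reach. By the method of rotations, a bound for all odd $\Omega\in\L^1$ amounts to a bound for $\mathrm{p.v.}\int\Gamma(s,s)\,ds/s$. That form contains the trilinear Hilbert transform studied in \cite{O2}, and we prove nothing about it. We also do not consider quasi-Banach estimates for the dual operators.

\section{Local telescoping}\label{sec:tel}
We work in base four. Let $\D$ be the set of squares $Q=I\times J$ whose sides are intervals $[4^kn,4^k(n+1))$ of the same length. Each square has sixteen children. A \emph{convex tree} with root $R$ is a finite set $\T\subseteq\D$ of subsquares of $R$ which contains, with each square, all of its ancestors up to $R$. Its \emph{leaves} are the squares outside $\T$ whose parent is in $\T$. They form a partition $\mathcal L(\T)$ of $R$. Averages are denoted by $\E_{x\in I}$ or $\langle\cdot\rangle_Q$. The uncentered maximal operators in the first and second variable are denoted by $\M_1$ and $\M_2$. Until Section \ref{sec:ex}, the functions $F,G,F_j$ are bounded and real-valued, which is no loss of generality.

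For a bounded interval $J$, let $D_J(F,G)(x,x')$ be the standard deviation of the four numbers $\E_{y\in J'}F(x,y)G(x',y)$, where $J'$ runs over the quarters of $J$. Note that $D_J(F,G)(x,x')=D_J(G,F)(x',x)$. We also write
\[
F_J^*(x):=\sup_{J'\supseteq J}\E_{y\in J'}|F(x,y)|,
\]
the supremum being over all bounded intervals. Thus $F_J^*(x)\le\M_2F(x,y)$ for every $y\in J$.

There are three ways to group the quarters of $J$ into two halves $J_+,J_-$. Each gives a function
\[
d(x,x'):=\tfrac12\big(\E_{y\in J_+}-\E_{y\in J_-}\big)F(x,y)G(x',y),
\]
and $D_J(F,G)^2$ is the sum of the three functions $d^2$. In this section we may therefore fix one grouping and estimate $d^2$. We pass from a square to its children by first halving $J$ into $J_\pm$, then halving once more in $y$, and then twice in $x$. If a quantity $\B$ attached to a product set takes the values $\B_\pm$ on its two halves, its \emph{increment} is $\Delta\B:=\frac12(\B_++\B_-)-\B$.

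It will suffice to consider finitely many squares. Replacing the functions by their averages over the cells of a fine grid and passing to the limit, we may assume that all operators below are matrices. We use that, for a convex increasing function $f$ on $[0,\infty)$ with $f(0)=0$, the map $M\mapsto\tr f(M)$ is convex and increasing on positive semidefinite matrices, and that $\tr f(WW^*)=\tr f(W^*W)$.

Given a product set $I\times J$ and a weight $\omega>0$ on $I$, define $W:\L^2(J)\to\L^2(I)\oplus\L^2(I)$, with normalized measures, by
\begin{equation}\label{W}
Wg:=\big(\sqrt\omega\,\E_{y\in J}F(\cdot,y)g(y),\ \sqrt\omega\,\E_{y\in J}G(\cdot,y)g(y)\big).
\end{equation}
The matrix $M:=WW^*$ is an average over $y\in J$, while $W^*W$ is an average over $x\in I$ and increases with $\omega$. Hence $\tr f(M)$ has a nonnegative increment under every halving, and it increases with $\omega$. The first halving replaces $M$ by $M\pm Z$, where the off-diagonal block of $Z$ has the kernel $\sqrt{\omega(x)\omega(x')}\,d(x,x')$.

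The choice $f(t)=t^2$ gives a form of the tree estimate from \cite{Kov}.

\begin{lemma}\label{lem:L4}
For every convex tree $\T$,
\[
\sum_{Q\in\T}|Q|\,\E_{x,x'\in I}D_J(F,G)^2\lesssim\Big(\sum_{Q\in\mathcal L(\T)}|Q|\langle F^2\rangle_Q^2\Big)^{1/2}\Big(\sum_{Q\in\mathcal L(\T)}|Q|\langle G^2\rangle_Q^2\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Take $\omega=1$. The increment of $\tr M^2$ under the first halving is $\tr Z^2\ge2\E d^2$. Multiply by $|Q|$, telescope over $\T$, and use $\tr M^2\le(\langle F^2\rangle_Q+\langle G^2\rangle_Q)^2$ on the leaves. Then replace $(F,G)$ by $(aF,G/a)$ and optimize in $a>0$.
\end{proof}

For $\sigma>0$ we define the regularized entropy
\[
\En_\sigma(M):=\tr\big((M+\sigma)\log(1+M/\sigma)\big).
\]
It satisfies $0\le\En_\sigma(M)\le(1+\log(1+\|M\|/\sigma))\tr M$. The next lemma is a finite difference form of the quantum Cram\'er--Rao inequality, see \cite{Petz}.

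\begin{lemma}\label{lem:ent}
Let $M,Z,T$ be real symmetric matrices with $M\pm Z\ge0$, and let $\Delta\En_\sigma:=\frac12(\En_\sigma(M+Z)+\En_\sigma(M-Z))-\En_\sigma(M)$. Then
\[
(\tr TZ)^2\le2\,\Delta\En_\sigma\,\tr\big(T(M+\sigma)T\big).
\]
\end{lemma}
\begin{proof}
Let $g(t):=\En_\sigma(M+tZ)$. Work in an orthonormal eigenbasis of $M+tZ+\sigma$, with eigenvalues $\mu_a$. By the formula for the second derivative of a trace function, and since the logarithmic mean is at most the arithmetic mean,
\[
g''(t)=\sum_{a,b}\frac{\log\mu_a-\log\mu_b}{\mu_a-\mu_b}Z_{ab}^2\ge\sum_{a,b}\frac{2Z_{ab}^2}{\mu_a+\mu_b}.
\]
The Cauchy--Schwarz inequality gives $|\tr TZ|\le g''(t)^{1/2}(\tr T(M+tZ+\sigma)T)^{1/2}$. Integrate against the probability measure $(1-|t|)\,dt$ on $[-1,1]$ and apply the Cauchy--Schwarz inequality again. This measure has mean zero, and the integral of $g''$ against it is $2\Delta\En_\sigma$.
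\end{proof}

\begin{proposition}\label{prop:coupling}
Let $|F|,|G|\le1$, $0<\delta\le1/2$ and $R\in\D$. Suppose that the functions $\pi_Q:I\times I\to[0,1]$, for $Q\subseteq R$, and $w\ge0$ satisfy
\[
\E_{x'\in I}\pi_Q(x,x')\le w(x,y),\qquad\E_{x'\in I}\pi_Q(x',x)\le w(x,y)
\]
for almost every $(x,y)\in Q$. Then
\[
\sum_{Q\subseteq R}|Q|\,\E_{x,x'\in I}\pi_QD_J(F,G)^2\lesssim\log(1/\delta)\int_R(w+\delta).
\]
\end{proposition}
\begin{proof}
We may assume $w\le1$. The weight $\omega_J(x):=\delta+\operatorname{ess\,inf}_{y\in J}w(x,y)$ dominates both marginals of $\pi_Q$ and increases as $J$ shrinks. These properties survive averaging $\pi_Q$ and $\omega_J$ over a fine grid. Use $\omega=\omega_J$ in \eqref{W}. Let $T$ be the symmetric matrix whose diagonal blocks vanish and whose off-diagonal block has the kernel $\pi_Qd/\sqrt{\omega(x)\omega(x')}$. With $X:=\E_{x,x'}\pi_Qd^2$ we have
\[
\tr TZ=2X,\qquad\tr T^2\le2\delta^{-2}X.
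\]
The square of the kernel of the first component of $TW$ is
\[
\frac{(\E_{x'}\pi_Q(x,x')d(x,x')G(x',y))^2}{\omega(x)}\le\frac{\E_{x'}\pi_Q}{\omega(x)}\,\E_{x'}\pi_Qd^2\le\E_{x'}\pi_Qd^2.
\]
The second component is bounded using the other marginal. Thus $\tr TMT\le2X$, and Lemma \ref{lem:ent} with $\sigma=\delta^2$ gives $X\le2\Delta\En_\sigma$ for the first halving. The other halvings have nonnegative increments, and changing to the weights of the children increases the entropy. We telescope down to a fixed generation, where $\En_\sigma(M)\lesssim\log(1/\delta)\langle w+\delta\rangle_Q$.
\end{proof}

The second estimate gains on the rows where $F$ has small density.

\begin{proposition}\label{prop:rows}
Let $|F|,|G|\le1$, $0<\delta\le1/2$ and $R\in\D$. Then
\[
\sum_{Q\subseteq R}|Q|\,\E_{x,x'\in I}\frac{D_J(F,G)^2}{F_J^*(x)+\delta}\lesssim\delta^{-\eps}\int_R(|F|+\delta).
\]
\end{proposition}
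\begin{proof}
Consider a product set $I\times J$ and weights $u(x),v(y)$ with values in $[\delta,5]$ such that
\begin{equation}\label{adm}
u\ge\E_{y\in J}|F|,\qquad v\ge\E_{x\in I}|F|.
\end{equation}
Let $\mathcal X:=\L^2(I,u\,dx/|I|)$ and $\mathcal Y:=\L^2(J,v\,dy/|J|)$. Define $P:\mathcal Y\to\mathcal X$ by $Pg:=u^{-1}\E_yFg$, so that $P^*V=v^{-1}\E_xFV$. By \eqref{adm}, both operators are contractions in the supremum norm, and by Schur's test also in the Hilbert space norms. With $G_{x'}:=G(x',\cdot)$ put
\[
A:=P^*P,\qquad C:=PP^*,\qquad B:=\E_{x'\in I}\langle\,\cdot\,,G_{x'}\rangle_{\mathcal Y}\,G_{x'},\qquad U=U_{x'}:=PG_{x'}.
\]
For $0<\lambda\le1/2$ let $L:=A(1-\lambda A)^{-1}$ and $\Phi:=\tr BL$. Equivalently,
\begin{align}
\Phi&=\E_{x'}\max_{V\in\mathcal X}\big\{2\langle U,V\rangle_{\mathcal X}-\langle V,(1-\lambda C)V\rangle_{\mathcal X}\big\}\label{var1}\\
&=\E_{x'}\max_{V\in\mathcal X}\big\{2\E_{x,y}FG_{x'}V-\E_xuV^2+\lambda\E_yv^{-1}(\E_xFV)^2\big\}.\label{var2}
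\end{align}
The maximizer is $V=(1-\lambda C)^{-1}U$, and $|V|\le2$ by the Neumann series. Set $\sigma:=\delta^5$. The quantity we telescope is
\[
\B:=\Phi+\lambda^{-1}\En_\sigma(B)+4\sigma\tr A^2+12(\E u+\E v).
\]
We have $\tr B\le\E v$ and
\begin{equation}\label{trA}
\tr A^2=\tr C^2=\E_{x,\tilde x,y,\tilde y}\frac{F(x,y)F(x,\tilde y)F(\tilde x,y)F(\tilde x,\tilde y)}{u(x)u(\tilde x)v(y)v(\tilde y)}\le\delta^{-4}.
\end{equation}
Consequently
\begin{equation}\label{Bsize}
0\le\B\lesssim\lambda^{-1}\log(1/\delta)(\E u+\E v).
\end{equation}
In the next two steps the weights are fixed, and \eqref{adm} is assumed on both halves. The last term of $\B$ then has increment zero.

\emph{Halving in $x$.} The space $\mathcal Y$ does not change, and $A,B$ are averages over $I$. So they become $A\pm\dot A$ and $B\pm\dot B$. Write the new values of $L$ as $\bar L\pm\dot L$. The resolvent $N:=(1-\lambda A)^{-1}=1+\lambda L$ becomes $N_\pm=\bar N\pm\lambda\dot L$, where $1\le N_\pm\le2$. Since $N^{-1}$ is the mean of $N_\pm^{-1}$,
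\[
N=N_+\bar N^{-1}N_-=\bar N-\lambda^2\dot L\bar N^{-1}\dot L.
\]
Thus $\bar L-L\ge\frac\lambda2\dot L^2$. Also $\dot L=N_+\dot AN_-$, so $\tr\dot L^2\le16\tr\dot A^2=16\Delta\tr A^2$. Lemma \ref{lem:ent} gives
\[
|\tr\dot B\dot L|\le\lambda^{-1}\Delta\En_\sigma(B)+\tfrac\lambda2\tr B\dot L^2+\tfrac\lambda2\sigma\tr\dot L^2.
\]
As $\Delta\Phi=\tr B(\bar L-L)+\tr\dot B\dot L$, we conclude that $\Delta\B\ge0$.

\emph{Halving in $y$.} Now $\mathcal X$ does not change, and $C,U$ become $C_\pm=C\pm\dot C$ and $U_\pm=U\pm\dot U$. The expression in braces in \eqref{var1} is the mean of the corresponding expressions for the halves. Each of these has a maximum which exceeds its value at the old maximizer $V$ by $\langle r_\pm,(1-\lambda C_\pm)^{-1}r_\pm\rangle\ge\|r_\pm\|^2$, where
\[
r_\pm:=U_\pm-(1-\lambda C_\pm)V=\pm Y(\lambda),\qquad Y(\lambda):=\dot U+\lambda\dot C(1-\lambda C)^{-1}U.
\]
The nonzero spectrum of $B$ is that of the kernel $\E_yvG_{x'}G_{x''}$ on $\L^2(I)$. This is an average over $J$, so $\Delta\En_\sigma(B)\ge0$. Hence
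\[
\Delta\B\ge\E_{x'}\|Y(\lambda)\|_{\mathcal X}^2+4\sigma\tr\dot C^2.
\]

\emph{Raising the weights.} Replace $u,v$ by $\tilde u\ge u$ and $\tilde v\ge v$, and let $a:=\E(\tilde u-u)+\E(\tilde v-v)$. Insert the old maximizer in \eqref{var2} and use $|V|\le2$, $|\E_xFV|\le2v$. This shows that $\Phi$ drops by at most $4a$. By the formula in \eqref{trA}, $\tr A^2$ drops by at most $2\delta^{-5}a$. The entropy does not drop, because the kernel $\E_yvG_{x'}G_{x''}$ increases with $v$ as an operator. So $\B$ does not decrease.

\emph{Telescoping.} On $Q\subseteq R$ we use
\[
u(x):=\delta+4\max\E_{y\in J'}|F(x,y)|,\qquad v(y):=\delta+4\max\E_{x\in I'}|F(x,y)|,
\]
with maxima over the squares $I'\times J'\in\D$ between $Q$ and $R$. The factor $4$ ensures \eqref{adm} during all four halvings. After the halvings we raise the weights to those of the children. By the weak type $(1,1)$ maximal inequality and $|F|\le1$, the sum of $|Q|(\E u+\E v)$ over one generation is $\lesssim\log(1/\delta)\int_R(|F|+\delta)$. With \eqref{Bsize} we obtain
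\begin{equation}\label{tel}
\sum_{Q\subseteq R}|Q|\big(\E_{x'}\|Y(\lambda)\|^2+\sigma\tr\dot C^2\big)\lesssim\lambda^{-1}\log^2(1/\delta)\int_R(|F|+\delta),
\end{equation}
where $Y$ and $\dot C$ refer to the first halving of $Q$.

\emph{Passing to $\lambda=0$.} The quantity we need is $\E_{x'}\|Y(0)\|^2=\E_{x,x'}d^2/u$, since $u\le4(F_J^*+\delta)$. For $n\ge1$, the $n$-th derivative of $Y$ on $[0,1/2]$ has norm $\lesssim_n\|\dot C\|$. Taking the $n$-th difference with step $\mu:=\sigma^{1/(2n)}/(2n)$ gives
\[
\|Y(0)\|^2\lesssim_n\sum_{i=1}^n\|Y(i\mu)\|^2+\sigma\tr\dot C^2.
\]
Apply \eqref{tel} with $\lambda=i\mu$, and choose $n$ so that $5/(2n)<\eps$.
\end{proof}

\section{Tree estimate}\label{sec:tree}
For a collection $\mathcal C\subseteq\D$ consider the model form
\[
\Theta^{\mathcal C}(F_1,F_2,F_3,F_4):=\sum_{Q\in\mathcal C}|Q|\,\E_{x,x'\in I}D_J(F_1,F_2)D_J(F_4,F_3).
\]
It is invariant under the permutations $(12)(34)$ and $(14)(23)$ of its arguments.

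\begin{proposition}\label{prop:tree}
Let $|F_j|\le1$ and let $\T$ be a convex tree with root $R$. Then
\begin{equation}\label{tree1}
\Theta^\T\lesssim|R|\min_j\langle|F_j|\rangle_R^{1-\eps}.
\end{equation}
If $\langle|F_1|\rangle_Q\le\delta$ and $\langle|F_3|\rangle_Q\le\delta$ for all $Q\in\T$, then
\begin{equation}\label{tree2}
\Theta^\T\lesssim|R|\,\delta^{8/7}.
\end{equation}
\end{proposition}
\begin{proof}
We may assume that the functions vanish outside $R$. For \eqref{tree1}, suppose that the minimum is attained at $j=1$ and equals $(2\delta)^{1-\eps}>0$. Apply the Cauchy--Schwarz inequality with the weight $\pi_Q:=\frac12((F_1)_J^*(x)+\delta)$. The sum containing $D_J(F_1,F_2)^2/\pi_Q$ is bounded by Proposition \ref{prop:rows}. The sum containing $\pi_QD_J(F_4,F_3)^2$ is bounded by Proposition \ref{prop:coupling} with $w=\M_1\M_2F_1+\delta$. Here $\int_Rw\lesssim\delta^{1-\eps}|R|$, by H\"older's inequality and the maximal theorem in $\L^{1/(1-\eps)}$. Since $\eps$ is arbitrary, \eqref{tree1} follows.

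For \eqref{tree2} we may now assume $0<\delta\le1/2$. On the leaves, the averages of $F_1^2$ and $F_3^2$ are at most $16\delta$. By Lemma \ref{lem:L4}, the sums containing $D_J(F_1,F_2)^2$ and $D_J(F_4,F_3)^2$ are both $\lesssim\delta|R|$. Put $\tau:=\delta^{1/3}$. On the part where $(F_3)_J^*(x')\le\tau$, Proposition \ref{prop:rows} improves the second bound to $\tau\delta^{1-\eps}|R|$. On the remaining part we may replace $F_2$ by its restriction to $\{\M_2F_3>\tau\}$, a set of measure $\lesssim\delta|R|/\tau$. Lemma \ref{lem:L4} then improves the first bound to $\delta(\delta/\tau)^{1/2}|R|$. By the Cauchy--Schwarz inequality, both parts are $\lesssim\delta^{7/6-\eps}|R|$.
\end{proof}

We use the following standard interpolation argument, see \cite{Th}. Let $\mathcal J:=\{j:p_j<\infty\}$. Suppose that a nonnegative form, homogeneous and countably subadditive in each argument, is
\begin{equation}\label{restr}
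\lesssim\big(\min_{j\in\mathcal J}|E_j|\big)^{1-\eps}\big(\max_{j\in\mathcal J}|E_j|\big)^{\eps}
\end{equation}
whenever $|F_j|\le\1_{E_j}$ for $j\in\mathcal J$ and $|F_j|\le1$ for $j\notin\mathcal J$. Then it is $\lesssim\prod_j\|F_j\|_{p_j}$. Indeed, for $j\in\mathcal J$ the decreasing rearrangement splits $F_j$ into pieces of support measure at most $2^k$ and height at most $2^{-k/p_j}a_{j,k}$, with $\|a_{j,\cdot}\|_{\ell^{p_j}}\lesssim\|F_j\|_{p_j}$. For $2\eps=\min_{\mathcal J}1/p_j$, a tuple of pieces contributes $\lesssim2^{-\eps(\max k_j-\min k_j)}\prod_ja_{j,k_j}$. H\"older's inequality sums these terms.

\begin{proposition}\label{prop:model}
If no two adjacent exponents are infinite, then $\Theta^\D\lesssim\prod_j\|F_j\|_{p_j}$.
\end{proposition}
\begin{proof}
By symmetry we may assume $1,3\in\mathcal J$. We verify \eqref{restr}. Let $E:=\bigcup_{\mathcal J}E_j$, $e:=\min_{\mathcal J}|E_j|$ and $\rho:=|E|/e$. For $n\ge0$ let $\mathcal C_n$ consist of the squares $Q$ with
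\[
2^{-n-1}<\sup_{Q\subseteq Q'\in\D}\langle\1_E\rangle_{Q'}\le2^{-n}.
\]
Squares in none of these collections contribute nothing. The maximal squares of $\mathcal C_n$ have total area at most $2^{n+1}|E|$, and the part of $\mathcal C_n$ below each of them is an increasing union of convex trees. Proposition \ref{prop:tree} and H\"older's inequality give
\[
\Theta^{\mathcal C_n}\lesssim\min\big(e\,(2^n\rho)^\eps,\ 2^{-n/7}\rho\,e\big).
\]
Using the first bound for $2^n\le\rho^7$ and the second otherwise, we get $\Theta^\D\lesssim\rho^{8\eps}e$.
\end{proof}

\section{Completing the proof of Theorem \ref{thm:hor}}\label{sec:hor}
Here we prove sufficiency; necessity is shown in Section \ref{sec:ex}. Fix exponents as in Proposition \ref{prop:model} and normalize $\|F_j\|_{p_j}=1$. By H\"older's inequality, $|\Gamma|\le1$.

For integers $j<l$, a \emph{$[j,l]$-block} is a continuous function on $\R^2$ with the following properties. It is supported in $[-4^l,4^l]^2$, has $\L^1$ norm at most one, is orthogonal to $1,s,t,st$, and is a linear combination of these monomials on each square in $\D$ of side $4^j$. Write $\phi(t):=(1-|t|)_+$ and $\phi_j(t):=4^{-j}\phi(4^{-j}t)$. A block has the form
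\begin{equation}\label{block}
\sum_{|a|,|b|\le n}c(a,b)\,\phi_j(s-4^ja)\phi_j(t-4^jb),\qquad n:=4^{l-j},
\end{equation}
where $\|c\|_{\ell^1(\Z^2)}\lesssim1$ and $c$ is orthogonal to $1,a,b,ab$. The point of the next lemma is that its bound does not depend on the differences $l-j$.

\begin{lemma}\label{lem:blocks}
Let $B_i$ be finitely many $[j_i,l_i]$-blocks with pairwise disjoint intervals $[j_i,l_i]$. Then $\sum_i|\langle B_i,\Gamma\rangle|\lesssim1$.
\end{lemma}
\begin{proof}
We suppress the index $i$ on the parameters. First we simplify $c$. On measures on $\{-n,\dots,n\}$ define the linear map $P$ by $P\delta_b:=\frac12(\delta_{b-e}+\delta_{b+e})$, where $e=n-|b|$. It preserves the mass and the first moment, fixes $\delta_{\pm n}$, and sends at least half of the interior mass to the endpoints. So its powers converge to the map $P^\infty\delta_b=\frac{n-b}{2n}\delta_{-n}+\frac{n+b}{2n}\delta_n$. Moreover, $(1-P^\infty)\delta_b=\sum_{r\ge0}(1-P)P^r\delta_b$ is a combination of second differences with coefficients of total size at most one. By orthogonality, $(P^\infty\otimes P^\infty)c=0$, and therefore
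\[
c=\big(1\otimes(1-P^\infty)\big)c+\big((1-P^\infty)\otimes P^\infty\big)c.
\]
Our condition on the exponents is invariant under exchanging the two coordinates. Hence it suffices to treat functions $B_i$ of the form \eqref{block} with
\[
c=\delta_a\otimes(\delta_{b+e}-2\delta_b+\delta_{b-e}),\qquad|a|\le n,\quad e>0,\quad|b|+e\le n.
\]

Let $\ell:=4^j$, $I_p:=[p,p+\ell)$, and
\[
f(q):=\E_{y\in I_q}F_1(x,y)F_2(x',y),\qquad g(q):=\E_{y\in I_q}F_4(x,y)F_3(x',y).
\]
Since $\phi_j(x'-x)=\ell^{-2}\int\1_{I_p}(x)\1_{I_p}(x')\,dp$, a change of variables in $q$ gives $|\langle B_i,\Gamma\rangle|\le\int_{\R^2}G_i$, where
\[
G_i(p,q):=\E_{x\in I_p}\E_{x'\in I_{p+a\ell}}|f(q+e\ell)-f(q)|\,|g(q+(b+e)\ell)-g(q+b\ell)|.
\]
Call $I_p$ a \emph{cell} if $p\in\ell\Z$. Call $p$ \emph{good} if this cell lies in the middle half of its ancestor of length $4^{l+1}$. Half of all cells have this property. By averaging over a common translation of the $F_j$, it suffices to prove
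\begin{equation}\label{good}
\sum_i\sum_{p,q\text{ good}}\ell^2G_i(p,q)\lesssim1.
\end{equation}

Choose a set $A\subseteq\{-n,\dots,n\}$ of four elements containing $0,e,b,b+e$. For good $q$, the four cells $I_{q+\alpha\ell}$, $\alpha\in A$, lie in one ancestor of length $4^{l+1}$. Each such quadruple meets at most twelve others. So the good $q$ can be colored with thirteen colors, in the same way in each ancestor, so that quadruples of one color are disjoint. Fix a color. There is a permutation of the cells within the ancestors which takes each quadruple of this color to the four children of one interval.

This permutation acts only on the base four digits of $y$ in the positions $j,\dots,l$. Different $i$ use disjoint positions, so together the permutations define one measure preserving bijection of the $y$-axis, up to null sets. For every $i$, it maps cells onto cells and quadruples of the chosen color onto quadruples of siblings. Do the same on the $x$-axis, with a set of four offsets containing $0$ and $a$.

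Let $\tilde F_j$ be the rearranged functions. Each triple $(i,p,q)$ with the chosen pair of colors determines a different square $Q\in\D$ of side $4\ell$, and
\[
\ell^2G_i(p,q)\lesssim|Q|\,\E_{x,x'\in I}D_J(\tilde F_1,\tilde F_2)D_J(\tilde F_4,\tilde F_3).
\]
Since $\|\tilde F_j\|_{p_j}=1$, we obtain \eqref{good} from $13^2$ applications of Proposition \ref{prop:model}.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{thm:hor}]
Let $\|\widehat K\|_\infty+[K]=1$. For $r>0$ take a smooth probability density $\varphi$ supported in $|z|<r/2$, with $\|\varphi\|_2\lesssim1/r$. Then
\begin{equation}\label{size}
\int_{r\le|z|\le2r}|K|\lesssim[K]+r\|K*\varphi\|_2\lesssim1.
\end{equation}

We first split $K$ into pieces with vanishing moments. Let $\chi$ and $\beta_\alpha$, $\alpha\in\{0,1\}^2$, be smooth functions supported in the unit disc, such that $\chi=1$ for $|z|\le1/2$ and the $\beta_\alpha$ are biorthogonal to the monomials $z^\alpha$. Put $\chi_k:=\chi(4^{-k}\cdot)$ and
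\[
U_k:=\chi_kK-\sum_\alpha\langle K,(4^{-k}z)^\alpha\chi_k\rangle\,16^{-k}\beta_\alpha(4^{-k}\cdot),\qquad K_k:=U_k-U_{k-1}.
\]
The coefficients in the sum are bounded because $\widehat K$ is bounded. We have $\langle U_k,\Gamma\rangle\to\langle K,\Gamma\rangle$ as $k\to\infty$. As $k\to-\infty$ we have $\langle U_k,\Gamma\rangle=\langle U_k,\Gamma-\Gamma(0)\rangle\to0$, since $\chi\cdot(\Gamma(4^k\cdot)-\Gamma(0))\to0$ in the Schwartz space. Thus $\Lambda_K=\sum_k\langle K_k,\Gamma\rangle$.

The function $K_k$ is supported in $|z|\le4^k$, is orthogonal to $1,s,t,st$, and has $\|K_k\|_1\lesssim1$ by \eqref{size}. For $|w|\le3\cdot4^j$ and $k\ge j+4$, \eqref{size} also gives
\[
\|K_k(\cdot-w)-K_k\|_1\lesssim4^{j-k}+\int_{4^k/8\le|z|\le4^k}|K(z-w)-K(z)|\,dz.
\]
Hence $\sum_{k\ge j}\|K_k(\cdot-w)-K_k\|_1\lesssim1$ for such $w$.

Next we approximate $K_k$ by blocks. Let $\Pi_j$ be the operator with the kernel
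\[
16^{j}\sum_{a,b\in\Z}\phi_j(s-4^ja)\phi_j(t-4^jb)\,\phi_j(s'-4^ja)\phi_j(t'-4^jb).
\]
It is symmetric and fixes $1,s,t,st$. Its kernel takes values in $[0,16^{-j}]$ and vanishes unless $|s-s'|,|t-t'|\le2\cdot4^j$. Therefore
\[
e_k(j):=\|K_k-\Pi_jK_k\|_1\le16^{-j}\int_{|w|\le3\cdot4^j}\|K_k(\cdot-w)-K_k\|_1\,dw.
\]
It follows that $e_k(j)\to0$ as $j\to-\infty$, and that $\sum_{k\ge j}e_k(j)\lesssim1$ for every $j$.

For $r\ge1$ let $j(k,r)$ be the largest $j\le k$ with $e_k(j)\le2^{-r}$, and put
\[
K_{k,r}:=\Pi_{j(k,r)}K_k-\Pi_{j(k,r-1)}K_k,
\]
omitting the second term for $r=1$. Then $K_k=\sum_rK_{k,r}$ in $\L^1$, and $2^rK_{k,r}$ is a bounded multiple of a block for the interval $A_{k,r}:=[j(k,r),k+1]$. If an integer $i$ lies in $A_{k,r}$, then either $k\in\{i-1,i\}$, or $j(k,r)<i+1\le k$ and so $2^{-r}<e_k(i+1)$. Thus
\[
\sum_{k,r}2^{-r}\1_{A_{k,r}}(i)\le2+2\sum_{k\ge i+1}e_k(i+1)\lesssim1.
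\]
Restrict to $|k|,r\le r_0$ and list $A_{k,r}$ with multiplicity $2^{r_0-r}$. The listed intervals have overlap $\lesssim2^{r_0}$. Coloring them greedily in the order of their left endpoints splits them into $\lesssim2^{r_0}$ families of disjoint intervals. Lemma \ref{lem:blocks}, applied to each family, gives
\[
\sum_{|k|,r\le r_0}2^{r_0-r}\,|\langle2^rK_{k,r},\Gamma\rangle|\lesssim2^{r_0}.
\]
Divide by $2^{r_0}$ and let $r_0\to\infty$.
\end{proof}

\section{Estimates for a sheared form}\label{sec:shear}
An atom on a short arc leads to a form in which the intervals for $y$ and $y'$ are displaced by a large multiple of $x'-x$. On triples $(x,x',J)$ define the measure $\nu$ by
\[
\int\Phi\,d\nu:=\sum_{k\in\Z}4^{-k}\iiint_{|x'-x|\le4^k/2}\Phi\big(x,x',[y,y+4^k)\big)\,dxdx'dy.
\]
Write $s:=x'-x$. For $\theta\in\R$ put
\[
\Xi_\theta(F_1,F_2,F_3,F_4):=\int D_{J-\theta s}(F_1,F_2)\,D_J(F_4,F_3)\,d\nu.
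\]
The measure $\nu$ is invariant under $J\mapsto J-\theta s$ and under exchanging $x$ and $x'$. So the permutations $(12)(34)$ and $(14)(23)$ only change the sign of $\theta$.

If $\Phi\ge0$ vanishes for $|J|>4^{k_0}$ and $z$ is uniformly distributed in $[0,4^{k_0})^2$, then
\begin{equation}\label{avg}
\int\Phi\,d\nu\le2\,\E_z\sum_{Q\in\D+z}|Q|\,\E_{x,x'\in I}\Phi(x,x',J).
\end{equation}
This transfers the estimates of Section \ref{sec:tel} to $\nu$. Lemma \ref{lem:L4} and Jensen's inequality give
\begin{equation}\label{L4}
\int D_J(F,G)^2\,d\nu\lesssim\|F\|_4^2\|G\|_4^2.
\end{equation}

\begin{lemma}\label{lem:global}
Let $|F|,|G|\le\1_E$ with $|E|<\infty$, and let $0<\kappa\le1/2$. Then
\begin{equation}\label{gA}
\int\frac{D_J(F,G)^2}{F_J^*(x)+\kappa}\,d\nu\lesssim\kappa^{-\eps}\big(\|F\|_1+\kappa|E|\big).
\end{equation}
Suppose that $0\le\pi\le1$, and that the marginals $\E_{|s|\le|J|/2}\,\pi(x,x+s,J)$ and $\E_{|s|\le|J|/2}\,\pi(x-s,x,J)$ are at most $w(x,y)$ for all $y\in J$. Then
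\begin{equation}\label{gB}
\int\pi\,D_J(F,G)^2\,d\nu\lesssim\log(1/\kappa)\Big(\sup_{|U|\le\kappa^{-2}|E|}\int_Uw+\kappa|E|\Big).
\end{equation}
\end{lemma}
\begin{proof}
Set $\pi=0$ for $|s|>|J|/2$. By \eqref{avg} we may work in a fixed grid. The maximal squares in which $E$ has density greater than $\kappa^2$ cover a set $U$ with $|U|\le\kappa^{-2}|E|$. In each of them apply Propositions \ref{prop:rows} and \ref{prop:coupling} with $\delta=\kappa^3$. Any finite set of the remaining squares is covered by convex trees with disjoint roots, on whose leaves $E$ has density at most $16\kappa^2$. By Lemma \ref{lem:L4}, the sum of $|Q|\,\E D_J(F,G)^2$ over these squares is $\lesssim\kappa^2|E|$.
\end{proof}

To allow an infinite exponent we need one more fact. A set of small planar density is rarely dense along two directions at the same scale.

\begin{lemma}\label{lem:cross}
Let $E\subseteq\R^2$ have finite measure, let $e_1,e_2$ be linearly independent vectors, and let $\eta,\mu>0$. Let $Z$ be the set of $z$ for which there is $k\in\Z$ with
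\[
\min_{i=1,2}\E_{|s|\le4^k/2}\1_E(z+se_i)>\eta,\qquad\sup_{r\ge4^k}\E_{|s_1|,|s_2|\le r}\1_E(z+s_1e_1+s_2e_2)\le\mu.
\]
Then $|Z|\lesssim\mu\eta^{-2}|E|$.
\end{lemma}
\begin{proof}
We may assume that $e_1,e_2$ is the standard basis and that $|k|\le k_0$. Translate the grid at random. With probability $(3/4)^2$, the two segments through $z\in Z$ lie in one square $Q$ of side $4^{k+1}$. In that case the averages $a_Q(y):=\E_{x\in I}\1_E$ and $b_Q(x):=\E_{y\in J}\1_E$ exceed $\eta/4$ at $z$, while $E$ has density at most $4\mu$ in $Q$ and in all its ancestors. It suffices to bound the measure of the set of points with these properties in a fixed grid.

As $Q$ shrinks from side $4^{k_0+1}$, the averages $a_Q$ and $b_Q$ are martingales. Attach to each a switch, initially off, which is turned on when the martingale exceeds $\eta/4$ and off when it falls below $\eta/8$. By Doob's maximal and upcrossing inequalities, the number of times a switch is turned on has integral $\lesssim|E|/\eta$.

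Each of our points lies in a square of density at most $4\mu$ at which one switch is being turned on and the other is on. Inside this square, the history of one switch depends only on $y$ and that of the other only on $x$. Each switch is on in a proportion at most $32\mu/\eta$ of the square. Multiplying the two bounds proves the lemma.
\end{proof}

Let $\M_*$ be the maximal operator over closed axis-parallel rectangles. For $0<|E|<\infty$ and $0<\lambda\le1$ put
\[
H_\lambda:=\{\lambda/2<\M_*\M_*\1_E\le\lambda\}.
\]
Then $|H_\lambda|\lesssim\lambda^{-2}|E|$, and the sets $H_{2^{-n}}$, $n\ge0$, partition the plane.

\begin{proposition}\label{prop:shear}
The following estimates hold uniformly in $\theta$. If $|F_j|\le\1_{E_j}$ for all $j$, then
\begin{equation}\label{sh1}
\Xi_\theta\lesssim\big(\min_j|E_j|\big)^{1-\eps}\big(\max_j|E_j|\big)^\eps.
\end{equation}
If three of the $|F_j|$ are at most $\1_E$ and the remaining one is at most $\1_{H_\lambda}$, then
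\begin{equation}\label{sh2}
\Xi_\theta\lesssim\lambda^{1/15}|E|.
\end{equation}
\end{proposition}
\begin{proof}
Write $\alpha:=D_{J-\theta s}(F_1,F_2)$ and $\beta:=D_J(F_4,F_3)$.

For \eqref{sh1} we may assume that $|E_1|$ is minimal. Let $E:=\bigcup_jE_j$, $\kappa:=|E_1|/(2|E|)$ and $\pi:=(F_1)^*_{J-\theta s}(x)$. By \eqref{gA} and \eqref{L4},
\[
\int\frac{\alpha^2}{\pi+\kappa}\,d\nu\lesssim\kappa^{-\eps}|E_1|,\qquad\int\kappa\beta^2\,d\nu\lesssim|E_1|.
\]
For $y\in J$ we have $\pi\le\M_2F_1(x,y-\theta s)$. So in \eqref{gB} we can take for $w$ the sum of the maximal functions of $\M_2F_1$ along the vectors $(0,\theta)$ and $(1,\theta)$. Then $\|w\|_{1/(1-\eps)}\lesssim|E_1|^{1-\eps}$ uniformly in $\theta$, and H\"older's inequality gives $\int\pi\beta^2d\nu\lesssim\kappa^{-4\eps}|E_1|$. The Cauchy--Schwarz inequality proves \eqref{sh1}.

For \eqref{sh2} we may assume $|F_2|\le\1_{H_\lambda}$. Let $\tau:=\lambda^{1/7}$. Apply \eqref{gA} with the set $E\cup H_\lambda$, with $\kappa=\lambda^2/2$, and with each of $F_1,F_4,F_3$ in the role of $F$. It gives $\int(\alpha^2+\beta^2)\,d\nu\lesssim\lambda^{-\eps}|E|$. It also shows that the part of $\Xi_\theta$ where one of the three numbers
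\[
(F_1)^*_{J-\theta s}(x),\qquad(F_4)_J^*(x),\qquad(F_3)_J^*(x')
\]
is at most $\tau$ is $\lesssim\tau^{1/2}\lambda^{-\eps}|E|$. Now let $\pi$ be the indicator of the set where all three exceed $\tau$ and $\alpha\ne0$. We shall dominate its marginals by a function $w$ with $\|w\|_1\lesssim\tau|E|$. Then \eqref{gB} with $\kappa=\tau/2$ gives $\int\pi\beta^2d\nu\lesssim\tau\log(2/\tau)|E|$, and \eqref{sh2} follows.

Let $\tilde E:=\{\M_2\1_E>\tau\}$. Then $|\tilde E|\lesssim|E|/\tau$, and $\tilde E$ has density at most $\lambda/\tau$ in every axis-parallel rectangle that meets $H_\lambda$. If $\pi(x,x',J)=1$, then $\{x'\}\times(J-\theta s)$ meets $H_\lambda$, and the segments
\[
\{x\}\times(J-\theta s),\qquad\{x\}\times J,\qquad\{x'\}\times J
\]
lie in $\tilde E$. Fix $z=(x,y)$ with $y\in J$, and suppose that one of the two marginals at $(x,J)$ is nonzero. Then $z\in\tilde E$.

If $|\theta|<1$, the square of side $4|J|$ centered at $z$ meets $H_\lambda$. Each $s$ counted by the marginal supplies a vertical segment of $\tilde E$ of length $|J|$ in this square. So the marginal is $\lesssim\lambda/\tau\le\tau^2$, and a multiple of $\tau^2\1_{\tilde E}$ serves as $w$.

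If $|\theta|\ge1$, we use
\begin{align*}
\pi(x,x+s,J)&\le\1_{\tilde E}(z+s(1,0))\,\1_{\tilde E}(z-s(0,\theta)),\\
\pi(x-s,x,J)&\le\1_{\tilde E}(z-s(1,0))\,\1_{\tilde E}(z-s(1,\theta)).
\end{align*}
Take $e_1=(1,0)$, and $e_2=(0,\theta)$ or $e_2=(1,\theta)$. For $r\ge|J|$, the parallelogram in Lemma \ref{lem:cross} fills a quarter of the rectangle $z+[-2r,2r]\times[-2|\theta|r,2|\theta|r]$, and this rectangle meets $H_\lambda$. Hence the marginal is at most $\tau^2$, unless $z$ belongs to the union $Z$ of the two exceptional sets of Lemma \ref{lem:cross} for $\tilde E$, $\eta=\tau^2$ and $\mu=4\lambda/\tau$. Since $|Z|\lesssim\lambda\tau^{-6}|E|=\tau|E|$, we can take $w=\tau^2\1_{\tilde E}+\1_Z$.
\end{proof}

\section{Completing the proof of Theorem \ref{thm:rough}}\label{sec:rough}
For fixed Schwartz functions, $\Lambda_K$ depends continuously on the mean zero function $\Omega\in\L^1$. So it suffices to prove a uniform bound for atoms. An atom on a long arc is a sum of boundedly many bounded multiples of atoms on arcs of length at most $1/10$. After reflecting and exchanging the coordinates, we may thus assume that $\Omega$ is an atom supported where the polar angle satisfies $|\vartheta|\le\pi/3$.

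For $h\in\L^1(\R)$ and $N>1$ put
\[
\Lambda^N[h]:=\int_{1/N}^N\int_\R h(u)\Gamma(s,su)\,du\,\frac{ds}s,
\]
and write $\Lambda[h]$ for the limit as $N\to\infty$. If $u=\tan\vartheta$ and $h(u)\,du=\Omega(\vartheta)\,d\vartheta$, polar coordinates give
\begin{equation}\label{polar}
\Lambda_K=\Lambda[h]-\Gamma(0)\int\Omega(\vartheta)\log\cos\vartheta\,d\vartheta.
\end{equation}
The last term is controlled by H\"older's inequality. A dilation of the variable $y$ replaces $h$ by an $\L^1$ normalized dilate, and it does not affect the constants in any of our estimates. We may therefore assume that, for some $\theta\in\R$,
\[
\operatorname{supp}h\subseteq[\theta,\theta+1],\qquad|h|\le1,\qquad\int h=0.
\]
Let $h=\sum_{j\in\Z}h_j$ be a smooth Littlewood--Paley decomposition, with $\widehat{h_j}$ supported where $2^{j-1}\le|\tau|\le2^{j+1}$. It converges in $\L^1$, and $\|h_j\|_1\lesssim\min(1,2^j)$.

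\begin{lemma}\label{lem:unif}
Under the hypotheses of Proposition \ref{prop:shear}, $|\Lambda^N[h_j]|$ is $\lesssim\min(1,2^j)$ times the right-hand side of \eqref{sh1} or \eqref{sh2}, respectively.
\end{lemma}
\begin{proof}
We have $h_j=h_j*\psi^j$, where $\psi^j$ is a normalized dilate of a fixed Schwartz function $\psi$ whose Fourier transform has compact support in $[-1/8,1/8]\setminus\{0\}$. By dilation invariance it suffices to bound $\Lambda^N[\psi(\cdot-\theta)]$ uniformly in $\theta\in\R$.

Let $\mathfrak h:=\1_{[0,1/2)}-\1_{[1/2,1)}$. Its Fourier transform has no zeros in $0<|\xi|<2$. Fix $x$ and $4^k/8<s\le4^k/2$, and put
\[
f(y):=F_1(x,y)F_2(x+s,y),\qquad g(y):=F_4(x,y)F_3(x+s,y).
\]
The function $f_k(y):=\int f(y+4^kt)\mathfrak h(t)\,dt$ is bounded in absolute value by $D_{[y,y+4^k)}(F_1,F_2)(x,x+s)$, and similarly for $g_k$. Define $\varrho_s$ by $\widehat{\varrho_s}(\tau):=\widehat\psi(\tau)/|\widehat{\mathfrak h}(4^k\tau/s)|^2$. Then $|\varrho_s(v)|\lesssim(1+v^2)^{-1}$ uniformly in $s$. By Plancherel's theorem,
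\[
\iint f(y)g(y+su)\psi(u-\theta)\,dydu=\iint f_k(y)g_k(y+(\theta+v)s)\varrho_s(v)\,dydv.
\]
Hence $|\Lambda^N[\psi(\cdot-\theta)]|\lesssim\int\Xi_{\theta+v}\,(1+v^2)^{-1}dv$, and Proposition \ref{prop:shear} applies.
\end{proof}

\begin{lemma}\label{lem:decay}
There is $c>0$ such that $|\Lambda^N[h_j]|\lesssim2^{-cj}\prod_i\|F_i\|_4$ for $j\ge0$.
\end{lemma}
\begin{proof}
For a bounded function $b\ge0$ let $\|b\|_S$ be the best constant in
\[
S_b(F,G):=\int_0^\infty\!\!\iint b(s\eta)\Big|\int F(x,y)G(x+s,y)e^{-2\pi iy\eta}dy\Big|^2d\eta\,dx\,\frac{ds}s\le C\|F\|_4^2\|G\|_4^2.
\]
Truncating in $s$ shows that it can be tested on Schwartz functions. It is monotone, subadditive, and invariant under dilation and reflection of $b$. By Plancherel's theorem and the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|\Lambda^N[g]|\le\big\||\widehat g|\big\|_S\prod_i\|F_i\|_4.
\end{equation}
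By \eqref{L4}, the bound for $f_k$ above and Plancherel's theorem, $\|b\|_S$ is finite for the indicator of $1/16\le|\tau|\le1/8$. Therefore
\begin{equation}\label{star}
\|b\|_S\lesssim\sum_{n\in\Z}\ \sup_{2^n\le|\tau|\le2^{n+1}}b(\tau).
\end{equation}
We claim that there is $c_0>0$ with
\begin{equation}\label{unit}
\|\1_{[\lambda-1,\lambda+1]}\|_S\lesssim\lambda^{-c_0},\qquad\lambda\ge2.
\end{equation}
This implies the lemma. Indeed, $|\widehat h|$ is the modulus of the Fourier transform of a bounded function on $[0,1]$, so by the Sobolev embedding $\sum_{n\in\Z}\sup_{[n-1,n+1]}|\widehat h|^2\lesssim1$. Thus $|\widehat h|$ exceeds $a>0$ on $\lesssim a^{-2}$ of these intervals. For large $j$, \eqref{star} and \eqref{unit} give $\||\widehat{h_j}|\|_S\lesssim a+a^{-2}2^{-c_0j}$, and we take $a=2^{-c_0j/3}$. For bounded $j$, \eqref{star} suffices.

To prove \eqref{unit} we may assume that $\lambda$ is large. Fix $\chi\in C_c^\infty(-1,1)$ with $\widehat\chi\ge\1_{[-1,1]}$, and let
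\[
g(u):=(2\pi i\lambda)^{-2}\big(e^{2\pi i\lambda u}\chi(u)\big)''.
\]
Then $\widehat g(\tau)=(\tau/\lambda)^2\widehat\chi(\tau-\lambda)\ge\frac14\1_{[\lambda-1,\lambda+1]}(\tau)$, and $S_{\widehat g}(F,G)=\Lambda[g](F,G,G,F)$. It suffices to show $|\Lambda[g]|\lesssim\lambda^{-c_0}$ for Schwartz functions normalized in $\L^4$.

Let $1/\lambda\le\kappa\le1/4$. Split $\chi$ smoothly into pieces $\chi_0$ and $\chi_\pm$, supported in $[-2\kappa,2\kappa]$ and $\pm[\kappa,1]$, and split $g=g_0+g_++g_-$ accordingly. Each of the three terms has integral zero. Since $|\widehat{\chi_0}(\tau)|\lesssim\kappa(1+\kappa|\tau|)^{-3}$, \eqref{CS} and \eqref{star} give $|\Lambda[g_0]|\lesssim\kappa$.

For $g_+$ we exchange the roles of the coordinates. With $g^\sharp(v):=v^{-2}g_+(1/v)$, the substitutions $t=su$ and $v=1/u$ give
\[
\Lambda[g_+]=\int_0^\infty\!\!\int g^\sharp(v)\Gamma(tv,t)\,dv\,\frac{dt}t-\Gamma(0)\int g_+(u)\log u\,du.
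\]
The first term is $\Lambda[g^\sharp]$, evaluated at the transposes of $F_1,F_4,F_3,F_2$. Below, $C$ denotes an absolute constant. Integration by parts bounds the second term by $O(\kappa^{-C}/\lambda)$. The function $g^\sharp$ has integral zero. It equals $e^{2\pi i\lambda/v}$ times an amplitude supported in $[1,1/\kappa]$ with $C^1$ norm $O(\kappa^{-C})$. On this interval the second derivative of $\lambda/v-\tau v$ is at least $\lambda\kappa^3$. The vanishing integral, van der Corput's lemma and one integration by parts give
\[
|\widehat{g^\sharp}(\tau)|\lesssim\kappa^{-C}\min\big(|\tau|,\ \lambda^{-1/2},\ \lambda/|\tau|\big).
\]
By \eqref{CS} and \eqref{star}, $|\Lambda[g_+]|\lesssim\kappa^{-C}\lambda^{-1/2}\log\lambda$. The term $g_-$ is treated in the same way after reflecting $y$. Choosing $\kappa$ to be a small negative power of $\lambda$ proves \eqref{unit}.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{thm:rough}]
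It suffices to verify \eqref{restr} for $|\Lambda^N[h]|$, uniformly in $N$. First let $|F_j|\le\1_{E_j}$ for all $j$, and put $e:=\min_j|E_j|$ and $\rho:=\max_j|E_j|/e$. Lemmas \ref{lem:unif} and \ref{lem:decay} give
\begin{equation}\label{fin1}
|\Lambda^N[h]|\lesssim\rho^\eps e+\sum_{j\ge0}\min(\rho^\eps,2^{-cj}\rho)\,e\lesssim\rho^{2\eps}e.
\end{equation}
This settles the case of four finite exponents. In the situation of \eqref{sh2}, the same lemmas give
\begin{equation}\label{fin2}
|\Lambda^N[h]|\lesssim\lambda^{1/15}|E|+\sum_{j\ge0}\min(\lambda^{1/15},2^{-cj}\lambda^{-1/2})|E|\lesssim\lambda^{1/16}|E|.
\end{equation}

Now suppose that $p_i=\infty$ for exactly one $i$, and $|F_i|\le1$. Let $E$ be the union of the other three sets, let $e$ be the least of their measures, and put $\rho:=|E|/e$. Split $F_i$ along the sets $H_\lambda$, $\lambda=2^{-n}$. By \eqref{fin2}, the pieces with $\lambda\le\rho^{-16}$ contribute $\lesssim|E|/\rho=e$. The sum of the other pieces is supported in a set of measure $\lesssim\rho^{33}e$. By \eqref{fin1} it contributes $\lesssim\rho^{66\eps}e$. This proves \eqref{restr}.
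\end{proof}

\section{Counterexamples}\label{sec:ex}
We finish by proving necessity in the two theorems and the second assertion of Corollary \ref{cor}.

\subsection*{Two adjacent infinite exponents}
By symmetry let $p_2=p_3=\infty$. The kernel with symbol $m(\xi,\eta)=\xi/|(\xi,\eta)|$ belongs to the classes in both theorems. Take $F_j(x,y)=f_j(x)e^{-(y/L)^2}$ in \eqref{main}, divide by $L$, and let $L\to\infty$. For the Hilbert transform $H$ we obtain
\[
\Big|\int H(f_1f_4)f_2f_3\Big|\lesssim\|f_1\|_{p_1}\|f_4\|_{p_4}\|f_2\|_\infty\|f_3\|_\infty.
\]
This would make the Hilbert transform of a Gaussian integrable, which it is not.

\subsection*{Two opposite infinite exponents in Theorem \ref{thm:rough}}
By symmetry let $p_2=p_4=\infty$. Put $L:=8^{n+1}$, $h_0:=\1_{[0,1]}-\1_{[-1,0]}$ and $h(u):=Lh_0(L(u-1))$. The corresponding $\Omega$ in \eqref{polar} is a bounded multiple of an atom. Let $F_1$ be the indicator of $\{0\le x\le L,\ |y-x|\le1\}$, let $F_3$ be the indicator of $\{0\le x\le2L,\ |y-x|\le2\}$, and let
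\begin{align*}
F_2(x,y)&:=\sum_{k=1}^n\1_{[2\cdot8^k,\,3\cdot8^k]}(x-y)\,e^{-iL8^{-k}(x+y)},\\
F_4(x,y)&:=\sum_{k=1}^n\1_{[8^k,\,4\cdot8^k]}(y-x)\,e^{iL8^{-k}(x+y)}.
\end{align*}
Write $t=s+sv/L$ with $|v|\le1$. Suppose that $F_1(x,y)=1$ and that $(x+s,y)$ lies in the $k$-th band of $F_2$. Then $F_3(x+s,y+t)=1$, and $(x,y+t)$ lies in the $k$-th band of $F_4$. The product of the four functions is $e^{iav}$, where $a=8^{-k}s\in[1,4]$. Since $\int h_0(v)e^{iav}dv=2i(1-\cos a)/a$, we get $|\Lambda[h]|\gtrsim nL$. On the other hand, $\prod_j\|F_j\|_{p_j}\lesssim L$. Only $1\le s\le L$ contributes, so both bounds persist when $F_2,F_4$ are cut off to a large disc and all four functions are slightly mollified. Now let $n\to\infty$.

\subsection*{One derivative of the symbol}
We use the quadratic phase from the counterexample in \cite{MPTT}. The symbol
\[
m(\xi,\eta):=\frac{e^{2\pi i\xi\eta}}{1+\xi^2+\eta^2}
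\]
satisfies $|m(\zeta)|+|\zeta||\nabla m(\zeta)|\lesssim1$. For small $a>0$ let $F_1=F_3:=e^{2\pi ixy-\pi a(x^2+y^2)}$ and $F_2=F_4:=\overline{F_1}$. Then $\prod_j\|F_j\|_{p_j}\lesssim1/a$ for all exponents, and $\Gamma(s,t)=(4a)^{-1}e^{2\pi ist-\pi a(s^2+t^2)}$. Computing the Fourier transform of this Gaussian gives
\[
\Lambda_K=\frac1{4a\sqrt{1+a^2}}\int_{\R^2}\exp\Big(\frac{-\pi a(\xi^2+\eta^2)+2\pi ia^2\xi\eta}{1+a^2}\Big)\frac{d\xi d\eta}{1+\xi^2+\eta^2}.
\]
Dropping the imaginary part of the exponent changes the integral by $O(a)$, and what remains is $\gtrsim\log(1/a)$. Hence \eqref{main} fails as $a\to0$.

\end{document}
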